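\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{claim}{Claim}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Morse}{\operatorname{Morse}}

\begin{document}

\title{Lagrangian intersections and Morse number in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Arnold asked whether a Hamiltonian image of the zero section of $T^*Q$ that is transverse to the zero section must meet it in at least as many points as the Morse number of $Q$. We show that this fails for a closed orientable 4-manifold $Q$. In each dimension $n\ge4$ the shortfall can be arbitrarily large. The examples are based on the device for saving a generator with which Li separated rank from Heegaard genus.
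\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{Sintro}

The Morse number $\Morse(Q)$ of a closed manifold $Q$ is the least number of critical points of a Morse function on $Q$. A function $f$ on $Q$ determines a Lagrangian submanifold $L_f$ of $T^*Q$, the graph of $df$, which is Hamiltonian isotopic to the zero section. If $f$ is Morse, then $L_f$ meets the zero section transversely, at the critical points of $f$.

Let $i(Q)$ be the least number of points in which a Hamiltonian image of the zero section can meet the zero section transversely. The graphs $L_f$ show that $i(Q)\le\Morse(Q)$. Arnold asked whether equality always holds, see \cite{A} and the account in \cite[Section 1.1]{DG}. This is the Morse-number form of the Arnold conjecture for cotangent bundles.

Much is known in its favor. Hofer \cite{H} and Laudenbach and Sikorav \cite{LSi} bounded $i(Q)$ below by the sum of the Betti numbers. The method of \cite{LSi} also bounds it below by the stable Morse number, which is defined using functions on $Q\times\R^N$ that are quadratic at infinity. This proves the conjecture for surfaces and for simply connected manifolds of dimension at least six. Damian \cite{D} showed that the stable Morse number can be smaller than the Morse number. However, a function on $Q\times\R^N$ gives in general only an immersed Lagrangian in $T^*Q$, so his examples did not decide the question. For the role of the fundamental group in such estimates, see \cite{B,DG,OP}.

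Several forms of the conjecture for closed symplectic manifolds have recently been disproved. There are nondegenerate Hamiltonian diffeomorphisms with fewer fixed points than the Morse number in dimension twelve \cite{O1}, and others with fewer than the stable Morse number \cite{O2}. Counterexamples with degenerate fixed points or intersections are given in \cite{J,G}. These do not concern cotangent bundles, and we know of no published example with $i(Q)<\Morse(Q)$.

We show that such examples exist already in dimension four, where the Whitney trick is not available for cancelling critical points.

\begin{theorem}\label{Tclosed}
For every $n\ge4$ and $k\ge1$ there is a closed connected orientable $n$-manifold $Q$ with
\[
i(Q)\le 12k+2\qquad\text{and}\qquad \Morse(Q)\ge 16k+2 .
\]
In particular, there is a closed 4-manifold with $i(Q)\le14$ and $\Morse(Q)\ge18$.
\end{theorem}

This leaves three as the only dimension in which the conjecture is undecided. The manifold $Q$ is a double, and the work lies in constructing one half of it. Call a function on a manifold without boundary \emph{exhausting} if it is proper, is bounded below, and has compact critical set.

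\begin{theorem}\label{Tmain}
For every $n\ge4$ and $k\ge1$ there are a connected orientable open $n$-manifold $Z$, an exhausting function $f$ on $Z$, and a compactly supported Hamiltonian diffeomorphism $\psi$ of $T^*Z$ such that
\begin{enumerate}
\item $\psi(L_f)$ meets the zero section transversely in $6k+1$ points,
\item the large sublevel sets of $f$ can be built from handles of index at most two, and $\chi(Z)=1-2k$,
\item $\pi_1(Z)$ has rank at least $5k$.
\end{enumerate}
\end{theorem}

The construction starts from the key idea in Li's counterexample to the Rank versus Genus Conjecture \cite[Lemma 5.2]{Li}. Li glues two pieces along an annulus with core $x$. One piece needs as a generator a conjugate $h^{-1}xh$, where $h$ belongs to that piece. The other has a generator $b$ such that $bxb^{-1}$ is a word in its remaining generators. Then the single element $bh$ replaces both $b$ and $h^{-1}xh$. This saves a generator in a way that a handle decomposition need not be able to follow.

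We use two pieces of the same kind, but we lead the annulus between them along a loop that is a very long word in the other generators. Li's saving then becomes impossible even in the fundamental group. It can still be made by a Lagrangian. The reason is that a linear shear of $T^*\R$ fixes the zero section and turns the graph of $d(t^2)$ into the graph of $d(-t^2)$. After this change of sign in the directions normal to a 3-manifold containing the annulus, two critical circles cancel along the annulus.

Section~\ref{S2} recalls some Morse theory and deduces Theorem~\ref{Tclosed} from Theorem~\ref{Tmain}. Section~\ref{Scancel} contains two cancellation lemmas. In section~\ref{SN} we build a 3-manifold $N$, and in section~\ref{SZ} we obtain $Z$ from $N\times\R^{n-3}$. The rank is estimated in section~\ref{Srank}, by the method of Arzhantseva and Ol'shanskii \cite{AO}, and this finishes the proof. Section~\ref{Sopen} lists some questions.

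\section{Morse functions and doubles}\label{S2}

\begin{notation}
We write $r(G)$ for the rank of a group $G$, the least size of a generating set. A manifold is identified with the zero section of its cotangent bundle. All Hamiltonians have compact support. A sublevel set of an exhausting function is \emph{large} if its level exceeds every critical value.
\end{notation}

If a function $w$ on a manifold has compact support, then some Hamiltonian diffeomorphism takes $L_f$ to $L_{f+w}$. Indeed, translation of the fibers by $dw$ is a Hamiltonian flow, and its Hamiltonian can be cut off outside the compact set swept out by the moving part of $L_f$.

We use Morse's cancellation theorem in the following form, which controls the support.

\begin{theorem}[\cite{La}]\label{Tcancel}
Let $p$ and $q$ be nondegenerate critical points of a function $f$, and fix a gradient-like vector field. Suppose that the descending manifold of $p$ meets the ascending manifold of $q$ transversely in a single trajectory. Suppose also that, for some $\epsilon>0$, every other trajectory descending from $p$ crosses the level $f(q)-\epsilon$. Let $U$ be a neighborhood of the closure of the part of the descending manifold of $p$ in $\{f\ge f(q)-\epsilon\}$, containing no other critical point. Then $f$ can be changed on a compact subset of $U$ so that it has no critical point in $U$.
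\end{theorem}

The theorem is stated in \cite{La} for closed manifolds. It involves only a neighborhood of a compact set, so it applies to open manifolds too.

\begin{definition}\label{Dinsert}
Let $f$ be an exhausting function on an $n$-manifold, with a gradient-like field. Let $S$ be a framed $(i-1)$-sphere in the regular part of a level set $f^{-1}(h)$, and suppose $f\to\infty$ on every trajectory rising from $S$. The trajectories rising from a thin tubular neighborhood of $S$ in the level set then fill a product $S\times D^{n-i}\times[h,\infty)$. Replace this product by the trace of the surgery on $S$, followed by a product, with the standard function \cite[Theorem 3.12]{M}. We call this \emph{inserting an $i$-handle} along $S$.
\end{definition}

The new function is exhausting, and nothing changes outside the product. There is one new critical point. It has index $i$, its value is just above $h$, and its descending manifold meets the level $h$ in $S$. The large sublevel sets change by attaching an $i$-handle along a sphere homotopic to $S$. When $i=1$ we call the two points of $S$ the \emph{feet}, and we frame them so as to preserve orientability.

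\begin{proof}[Proof of Theorem~\ref{Tclosed} using Theorem~\ref{Tmain}]
Choose a large sublevel set $W=\{f\le h\}$ such that the Hamiltonian generating $\psi$ is supported over the interior of $W$. Let $Q$ be the double of $W$. Define $\widehat f$ to be $f$ on the first copy of $W$ and $2h-f$ on the second. This function is smooth if $f$ is used as the collar coordinate.

Let $\iota$ be multiplication by $-1$ in the cotangent fibers. It reverses the symplectic form, so $\iota\psi\iota$ is Hamiltonian, and it takes $L_{-f}$ to $\iota\psi(L_f)$. Apply $\psi$ to $L_{\widehat f}$ over the first copy of $W$, and $\iota\psi\iota$ over the second. The result is a Hamiltonian image of $Q$ meeting $Q$ transversely in $12k+2$ points.

Now consider any Morse function on $Q$, with $c_i$ critical points of index $i$. Since $Q$ retracts onto $W$, we have $r(\pi_1(Q))\ge5k$. Hence $c_1\ge5k$ and $c_{n-1}\ge5k$. If $n=4$, then $\chi(Q)=2\chi(W)=2-4k$, and
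\[
\textstyle\sum_i c_i=\chi(Q)+2(c_1+c_3)\ge16k+2 .
\]

If $n\ge5$, then $Q$ is obtained from $W$ by attaching handles of index at least three. So $b_1(Q)=b_1(W)$, and the retraction gives $b_2(Q)\ge b_2(W)$. By the Morse inequalities,
\[
c_2-c_1+c_0\ge b_2(Q)-b_1(Q)+b_0(Q)\ge\chi(W)=1-2k .
\]
Therefore $c_0+c_1+c_2\ge1-2k+2c_1\ge8k+1$. Turning the function upside down gives $c_n+c_{n-1}+c_{n-2}\ge8k+1$. The six indices are distinct, so again $\sum_i c_i\ge16k+2$.
\end{proof}

\section{Cancellation along an annulus}\label{Scancel}

In this section $t$ denotes the coordinate of $\R^j$, where $j\ge1$, and $e_1$ is the first basis vector. The first lemma is the only symplectic step in the construction. Note that the function in it may rise and fall along the arc between $\sigma$ and $m$.

\begin{lemma}\label{Lshear}
Let $F$ be a surface without boundary, and let $g$ be a Morse function on $F$ whose only critical points are a local maximum $m$ and a saddle $\sigma$. Let $\ell\subset F$ be a piecewise smooth embedded arc from $m$ through $\sigma$ to a point $z$. Suppose that
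\begin{enumerate}
\item $g>g(\sigma)$ on $\ell-\{\sigma\}$, and near $\sigma$ the arc is the ascending axis of a Morse chart,
\item the part of $\ell$ from $\sigma$ to $z$ is an ascending trajectory, and $g(z)>g(m)$.
\end{enumerate}
Then a Hamiltonian diffeomorphism of $T^*(S^1\times F\times\R^j)$ moves $L_{g+|t|^2}$ off the zero section.
\end{lemma}

\begin{proof}
We first cancel the critical points of $\kappa=-g+|t|^2$ on $F\times\R^j$. They are the local minimum $(m,0)$ and the point $(\sigma,0)$, which has index one.

Parametrize the part of $\ell$ from $\sigma$ to $m$ by $\lambda\in[0,1]$, and put $\rho(\lambda)=-g(\ell(\lambda))$. By (1), $\rho$ is strictly decreasing near $0$, and $\rho<\rho(0)$ on $(0,1]$. So there is a continuous strictly decreasing function $\widetilde\rho$ that equals $\rho$ on a short interval $[0,\lambda_0]$ and exceeds $\rho$ on $(\lambda_0,1]$. Follow the path
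\[
\lambda\longmapsto\Big(\ell(\lambda),\ \sqrt{\widetilde\rho(\lambda)-\rho(\lambda)}\;e_1\Big),
\]
and then go straight down the $e_1$-axis to $(m,0)$. The function $\kappa$ strictly decreases along this path. After smoothing it away from its ends, we may assume that the derivative of $\kappa$ along it is negative there.

This path and the part of $\ell\times\{0\}$ from $\sigma$ to $z$ form an embedded arc through $(\sigma,0)$. Choose a gradient-like field for $\kappa$ tangent to this arc. One trajectory descending from $(\sigma,0)$ then ends at $(m,0)$. By (2), the other passes below the level of $(m,0)$. Transversality is automatic, because the ascending manifold of a minimum is open. By Theorem~\ref{Tcancel}, there is a compactly supported function $w$ on $F\times\R^j$ such that $g-|t|^2+w$ has no critical point.

Regard these functions as functions on $S^1\times F\times\R^j$. The support of $w$ is still compact. So a Hamiltonian diffeomorphism $\psi_0$ takes $L_{g-|t|^2}$ to $L_{g-|t|^2+w}$, which misses the zero section.

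Let $\tau$ be the fiber coordinate of $T^*\R^j$. Let $\Phi$ be the symplectomorphism that is the identity on $T^*(S^1\times F)$ and is
\[
(t,\tau)\longmapsto(t-\tau,\tau)
\]
on $T^*\R^j$. It fixes the zero section and takes $\{\tau=2t\}$ to $\{\tau=-2t\}$. Hence $\Phi(L_{g+|t|^2})=L_{g-|t|^2}$, and $\Phi^{-1}\psi_0\Phi$ is the required diffeomorphism.
\end{proof}

The support in Lemma~\ref{Lshear} may extend far in the $t$-direction, so our other modifications have to avoid the whole of $S^1\times F\times\R^j$. The next lemma allows this.

\begin{lemma}\label{Lknot}
Let $g$ be an exhausting function on an orientable 3-manifold $N$, and let $q$ be a nondegenerate critical point of index one. Let $\gamma$ be a knot through $q$ that agrees near $q$ with the descending axis of a Morse chart, and suppose $g<g(q)$ on $\gamma-\{q\}$. Let $U$ be a neighborhood of $\gamma$ containing no other critical point.

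Then the manifold $N\times\R^j$ and the function $g+|t|^2$ can be modified inside $U\times\R^j$ so that the new function is exhausting and has no critical point in the modified part. The large sublevel sets change by attaching a 2-handle along a curve homotopic to $\gamma$.
\end{lemma}

\begin{proof}
Let $\xi_0$ be a gradient-like field for $g$ that is standard in the Morse chart. Choose $\delta>0$ so small that $\gamma\cap\{g\ge g(q)-2\delta^2\}$ is a segment of the descending axis. Let $\beta\ge0$ be a function equal to $1$ near $0$ and to $0$ on $[\delta,\infty)$. For $g+|t|^2$ we use the gradient-like field
\[
\beta(|t|)\,\xi_0+\textstyle\sum_i t_i\,\partial/\partial t_i .
\]
Where $|t|\ge\delta$, its trajectories are radial rays in the fibers $\R^j$.

Fix $h>g(q)+\delta^2$. The circle
\[
S=\big\{\big(x,\sqrt{h-g(x)}\;e_1\big):x\in\gamma\big\}
\]
lies in the level $h$, and $|t|>\delta$ on $S$. So we can insert a 2-handle along $S$, with any framing, inside $U\times\R^j$. Let $p$ be the new critical point.

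Consider the trajectory descending from $p$ through the point of $S$ over $x\in\gamma$. If $g(x)<g(q)-2\delta^2$, it crosses the level $g(q)-\delta^2$ while it is still a radial ray. Otherwise $x$ lies on the descending axis. If moreover $x\ne q$, the trajectory stays over the axis until it crosses that level. If $x=q$, it ends at $(q,0)$.

Over the Morse chart, the ascending manifold of $(q,0)$ is the product of the ascending disk of $q$ with $\R^j$, and this is transverse to $S$. Thus Theorem~\ref{Tcancel} applies to $p$ and $(q,0)$ with $\epsilon=\delta^2$. The relevant part of the descending manifold of $p$ lies over $\gamma$ or in the inserted handle. So the cancellation takes place within the modified copy of $U\times\R^j$.
\end{proof}

Lemma~\ref{Lknot} can be applied to several knots at once if their neighborhoods are disjoint.

\section{The construction of $N$}\label{SN}

We treat the case $k=1$ here. The general case is described in section~\ref{SZ}.

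Let $P$ be an open orientable surface with an exhausting Morse function $g_0$, a gradient-like field, and the following six critical points:
\begin{itemize}
\item two minima $o$ and $o'$ at level $0$;
\item a saddle $\sigma$ at level $2$, whose descending trajectories both end at $o$;
\item a saddle $\nu$ at level $5$, whose descending trajectories both end at $o'$;
\item a local maximum $m$ at level $6$, which caps one of the two level circles produced by $\nu$;
\item a saddle $\eta$ at level $9$, which joins the two components of $\{g_0\le8\}$.
\end{itemize}
These two components are an annulus $P_1$ containing $o$ and a disk $P_2$ containing $o'$. The feet of $\eta$, that is, the points where its descending trajectories meet level $8$, will be chosen in a moment.

Let $C$ be the circle of $P_2$ at level $3$. The descending trajectories of $\nu$ meet $C$ in two points. These divide $C$ into an arc that flows up to $m$ and an arc that flows up to $\partial P_2$. Let $J\subset C$ be a short closed arc containing one of the two points in its interior. One end of $J$ flows up to $m$. Let $T_2$ be the trajectory through the other end, and let $T_1$ be one of the ascending trajectories of $\sigma$.

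Place one foot of $\eta$ next to $T_2$, on the side away from the trajectories through $J$. Place the other next to $T_1$, on the side for which $T_1$ and $T_2$ are joined in level $10$ by a short arc crossing one ascending trajectory of $\eta$.

We now define an embedded arc $\ell$. It starts at $m$, descends a trajectory to one end of $J$, runs along $J$, and rises along $T_2$ to level $10$. It then follows the short arc to $T_1$ and descends to $\sigma$. Finally it rises along the other ascending trajectory of $\sigma$ to a point $z$ at level $7$. The only critical points on $\ell$ are $m$ and $\sigma$, and $\ell$ satisfies (1) and (2) of Lemma~\ref{Lshear}.

Let $\Omega$ be the region swept out by the interior of $J$ strictly between levels $3$ and $5$. It is disjoint from $\ell$. Choose three more trajectories on which $g_0\to\infty$:
\begin{itemize}
\item $T_3$ passes through the interior of $J$;
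\item $T_4$ starts at $o$ and crosses the circle of $\partial P_1$ that carries no foot of $\eta$;
\item $T_5$ starts at $o'$ and misses $J$ and the short arc in level $10$.
\end{itemize}
Then $T_4$ and $T_5$ miss $\ell$, and $T_3$ misses $\ell$ above level $3$.

Remove the two disks $\{g_0<1/4\}$ from $P$ and take the product with $S^1$. Fill in the two boundary tori by solid tori in which the $S^1$-fiber winds twice around the core. Call the resulting Seifert fibered manifold $N_0$. Lift $g_0$ and its gradient-like field to the product, and extend the function over the solid tori with values at most $1/4$. Let
\[
\mathcal A=S^1\times\ell\subset N_0 .
\]

Insert three 1-handles, with all feet at different $S^1$-coordinates:
\begin{enumerate}
\item one at level $1/2$, with feet over $T_4$ and $T_5$;
\item one at level $1/2$, with both feet over $T_5$;
\item one at level $4$, with feet over $T_5$ and $T_3$.
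\end{enumerate}
Let $N$ be the resulting 3-manifold. Its sublevel set $V$ at level $1$ is a handlebody of genus three.

We change the function in two more ways, and call the result $g$. Inside $V$ we replace it by a Morse function with one minimum and three critical points of index one, leaving it unchanged near $\partial V$. Near $S^1\times\{\nu\}$ and $S^1\times\{\eta\}$ we add a small multiple of $\cos\theta$, where $\theta\in S^1$, cut off by a bump function on $P$. Each of these two critical circles becomes a pair of nondegenerate critical points, of indices one and two. Let $q_\nu$ and $q_\eta$ be those of index one. Their descending axes lie over the descending trajectories of $\nu$ and $\eta$.

None of these changes affects a neighborhood of $\mathcal A$, where we still have $g=g_0$. The critical set of $g$ consists of the circles $S^1\times\{\sigma\}$ and $S^1\times\{m\}$ in $\mathcal A$, the points $q_\nu$ and $q_\eta$, and seven other nondegenerate points. Four of the seven lie in $V$, one comes from the third handle, and two have index two.

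Next we name some loops. Choose a basepoint in $V$, and use the first handle to connect it to the two solid tori. Let $a$ and $a'$ be the cores of the solid tori over $o$ and $o'$. Orient them so that
\[
x=a^2\qquad\text{and}\qquad x'=a'^2
\]
are the oriented $S^1$-fibers. Let $s$ run through the second handle, and let $b$ run once over $\sigma$ along its descending trajectories. Let $v$ rise over $P_1$ to $q_\eta$ and descend over $P_2$.

The loop $c$ rises over $T_5$ and passes through the third handle into $S^1\times\Omega$. There it moves to the descending axis of $q_\nu$. It rises to $q_\nu$ and returns to $V$ along the other half of the axis. This loop misses $\mathcal A$. Put $y=cx'c^{-1}$.

\begin{lemma}\label{Lgroup}
We have $\chi(N)=-3$ and
\[
\pi_1(N)=\langle a,b,a',c,s,v\mid bxb^{-1}=x,\ vx'v^{-1}=x\rangle .
\]
\end{lemma}

\begin{proof}
Up to homotopy, $N$ is $N_0$ with three arcs attached, and $\chi(N_0)=0$. The part of $N_0$ over $P_1$ has fundamental group $\langle a,b\mid bxb^{-1}=x\rangle$. The part over $P_2$ is a solid torus with core $a'$. The first handle joins these two parts, and the other two handles add the free generators $s$ and $c$. The product of $S^1$ with the band at $\eta$ adds the generator $v$ and the relation $vx'v^{-1}=x$.
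\end{proof}

\begin{lemma}\label{Lloops}
Let $u$ be any word in $a,b,a',c,s$. There are disjoint knots $\gamma_\nu$ and $\gamma_\eta$ in $N-\mathcal A$, freely homotopic to
\[
c^{-1}(yx')^3\qquad\text{and}\qquad v^{-1}u ,
\]
which satisfy the hypotheses of Lemma~\ref{Lknot} at $q_\nu$ and $q_\eta$ respectively.
\end{lemma}

\begin{proof}
The element $y$ is represented by a loop that goes through the third handle, around a fiber in $S^1\times\Omega$, and back through the handle. This loop lies in $\{g<9/2\}-\mathcal A$, and so does $x'$. The loop $c$ misses $\mathcal A$, passes once through $q_\nu$ along its descending axis, and is lower everywhere else. So $c^{-1}(yx')^3$ has a representative with these same three properties.

The loops $a,b,a',c,s$ lie in $\{g<8\}$. Hence $v^{-1}u$ is represented by the descending axis of $q_\eta$ down to level $8$, together with a path in $\{g<8\}$. That part of the axis misses $\mathcal A$. The set $\mathcal A\cap\{g<8\}$ consists of two half-open annuli, with boundary circles $S^1\times\{m\}$ and $S^1\times\{z\}$. Each crossing of the path with one of them can be pushed along the annulus and over its boundary circle. This makes the path disjoint from $\mathcal A$ without leaving $\{g<8\}$.

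By general position the two loops can be made smooth, embedded, disjoint from each other, and disjoint from all other critical points.
\end{proof}

\section{The construction of $Z$}\label{SZ}

Fix a word $u$ in $a,b,a',c,s$, to be specified in section~\ref{Srank}, and put
\[
\Pi_u=\big\langle a,b,a',c,s,v\ \big|\ bxb^{-1}=x,\ vx'v^{-1}=x,\ c=(yx')^3,\ v=u\big\rangle .
\]

\begin{lemma}\label{LZ}
For every $n\ge4$ and $k\ge1$ there are $Z$, $f$ and $\psi$ satisfying (1) and (2) of Theorem~\ref{Tmain}, with $\pi_1(Z)$ the free product of $k$ copies of $\Pi_u$.
\end{lemma}

\begin{proof}
Let $j=n-3$, and suppose first that $k=1$. Choose an open neighborhood $F$ of $\ell$ in $P$, and neighborhoods $U_\nu$ and $U_\eta$ of the knots in Lemma~\ref{Lloops}. Take them so small that $S^1\times F$, $U_\nu$ and $U_\eta$ are disjoint and contain no further critical points, and so that $g=g_0$ on $S^1\times F$.

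Apply Lemma~\ref{Lknot} to both knots, and let $(Z,f)$ be the result. A large sublevel set of $f$ is obtained from the product of a large sublevel set of $g$ with $D^j$ by attaching two 2-handles. A compact connected 3-manifold with nonempty boundary needs no 3-handles. So (2) holds, with $\chi(Z)=-3+2=-1$. By Lemma~\ref{Lgroup}, $\pi_1(Z)=\Pi_u$.

The manifold $Z$ contains $S^1\times F\times\R^j$ as an open subset, and there $f=g_0+|t|^2$. Outside this subset $f$ has exactly seven critical points, all nondegenerate. Let $\psi$ be the diffeomorphism given by Lemma~\ref{Lshear}, extended by the identity to $T^*Z$. Then $\psi(L_f)$ meets the zero section only at these seven points, and it agrees with $L_f$ near them. This proves (1).

For general $k$, start with $k$ copies of $N_0$ and insert the three handles in each. Join the copies by inserting $k-1$ further 1-handles at level $1/2$, with feet over the copies of $T_5$. Now $V$ is a handlebody of genus $3k$, and we give it a function with $3k+1$ critical points. Perform the remaining steps in each copy. The number of intersection points is $(3k+1)+k+2k=6k+1$. The Euler characteristic is $-3k-(k-1)+2k=1-2k$, and the fundamental group is the stated free product.
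\end{proof}

The next proposition is not needed for the proof, but it shows where Li's idea enters. Only four of the seven points above have index one. Part (1) is Li's saving of a generator. Part (2) is the trace of that saving which remains for every $u$.

\begin{proposition}\label{PLi}
\begin{enumerate}
\item If $u$ is a word in $a,a',s$ alone, then $\Pi_u$ is generated by $a$, $a'$, $s$ and $cv^{-1}b$.
\item For every $u$, the augmentation ideal of $\Z[\Pi_u]$ is generated as a left ideal by $a-1$, $a'-1$, $s-1$ and $(b-1)+v(c^{-1}-1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) The element $cv^{-1}b$ conjugates $x$ to $y$. So the subgroup generated by the four elements contains $y$, and hence $c=(yx')^3$. It contains $v=u$, and therefore $b$.

(2) Let $\mathcal J$ be the left ideal generated by the four elements. The elements $h\in\Pi_u$ with $h-1\in\mathcal J$ form a subgroup, which contains $a,a',s$. Since $(x-1)(b-1)=(b-1)(x-1)\in\mathcal J$, multiplying the fourth generator by $x-1$ gives $v(x'-1)(c^{-1}-1)\in\mathcal J$. Hence $y-1=c(x'-1)c^{-1}\in\mathcal J$. So the subgroup contains $y$, then $c$, then $b$, and finally $v$.
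\end{proof}

\section{Computing rank}\label{Srank}

It remains to choose $u$ so that no saving is possible in the group. The following lemma does this.

\begin{lemma}\label{Lrank}
There is a word $u$ in $a,b,a',c,s$ with $r(\Pi_u)\ge5$.
\end{lemma}

We will pass to a small cancellation quotient of a free product, and use Greendlinger's lemma. Lengths in its statement count syllables.

\begin{theorem}[{\cite[Theorem V.9.3]{LS}}]\label{TGreen}
Let $\mathcal R$ be a symmetrized set of relators in a free product, and let $0<\lambda\le1/6$. Suppose that each $R\in\mathcal R$ has length greater than $1/\lambda$, and that each piece of $R$ has length less than $\lambda|R|$. Then the normal form of every nontrivial element of the normal closure of $\mathcal R$ contains an initial segment of some cyclically reduced $R\in\mathcal R$, of length greater than $(1-3\lambda)|R|$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{Lrank}]
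Let
\[
D=\langle\alpha,\zeta\mid\alpha^4=\zeta^5=1,\ \alpha\zeta\alpha^{-1}=\zeta^2\rangle ,
\]
a group of order $20$. Let $E=D\times\langle\varepsilon_1\rangle\times\langle\varepsilon_2\rangle$, where each $\varepsilon_i$ has order two, and let
\[
G=E*\langle v\rangle*\langle s\rangle .
\]
Define elements of $G$ by
\[
a=\alpha\varepsilon_1,\qquad b=\varepsilon_2,\qquad a'=v^{-1}\alpha v,\qquad c=v^{-1}\zeta v .
\]
Together with $s$ and $v$ they generate $G$. They satisfy the first three relations of $\Pi_u$, because $x=\alpha^2$, $x'=v^{-1}\alpha^2v$ and $yx'=v^{-1}\zeta^2v$. So $\Pi_u$ maps onto
\[
\Gamma=G/\langle\!\langle v^{-1}u\rangle\!\rangle ,
\]
and it suffices to arrange that $r(\Gamma)\ge5$.

Let $A=\langle a,b\rangle\cong\Z_4\times\Z_2$. Killing $\zeta$ and $\alpha^2$ maps $E$ onto $\Z_2^3$, and the images of $A$ and $D$ together generate $\Z_2^3$. In particular $G$ maps onto $\Z_2^5$, so $r(G)\ge5$.

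Call the five words
\[
as,\qquad bs,\qquad abs,\qquad a's,\qquad cs
\]
\emph{blocks}. They generate the subgroup $G_0=\langle A,\ v^{-1}Dv,\ s\rangle$. For a large integer $d$, let $u_d$ be a de Bruijn word in the blocks. This is a product of $5^d+d-1$ blocks in which each of the $5^d$ sequences of $d$ blocks occurs exactly once. We take $u=su_d$, so that the relator is
\[
R=v^{-1}s\,u_d .
\]
In $R$ we count $v^{-1}s$ as one exceptional block. Below, $O(d)$ denotes a quantity bounded by an absolute constant times $d$.

\begin{claim}\label{Cpiece}
Let $d$ be large. The normal form of every nontrivial element of $\langle\!\langle R\rangle\!\rangle$, or that of its inverse, contains a subword of the cyclic word $R$ consisting of all but $O(d)$ of its blocks.
\end{claim}

\begin{proof}[Proof of Claim~\ref{Cpiece}]
Each block has two or four syllables, and no syllables cancel or combine where two blocks meet. The blocks are recovered from the cyclic word $R$ by cutting after each letter $s$. Any $d$ consecutive blocks occur at only one position in this cyclic word. The letter $s$ occurs only positively in $R$ and only negatively in $R^{-1}$. Hence every piece has length $O(d)$. Since $|R|\ge5^d$, Theorem~\ref{TGreen} applies with $\lambda|R|=O(d)$.
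\end{proof}

We describe subgroups of $G$ by graphs. A \emph{labelled graph} is a connected graph in which each vertex is a transitive right $E$-set, whose elements we call \emph{points}. Each edge is oriented, is labelled $s$ or $v$, and runs from a point to a point. A word is \emph{read} by following edges for the letters $s^{\pm1},v^{\pm1}$ and using the action for the letters in $E$. The \emph{group} $E_\omega$ of a vertex $\omega$ is the stabilizer of one of its points. If a finite labelled graph $Y$ has a base point, then the words read along closed paths at that point form a subgroup of $G$. Its rank is at most $b_1(Y)+\sum_\omega r(E_\omega)$.

For a subgroup $H$ of $G$, let $X_H$ be the labelled graph whose points are the cosets in $H\backslash G$ and whose vertices are the $E$-orbits. It has an edge from $p$ to $ps$ and an edge from $p$ to $pv$ for every point $p$. This is the quotient of the Bass--Serre tree of $G$ by $H$. So $H$ is the free product of the vertex groups and a free group of rank $b_1(X_H)$, see \cite{Se}. By Grushko's theorem, every finite connected subgraph $Y$ of $X_H$ satisfies
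\begin{equation}\label{Erank}
r(H)\ \ge\ b_1(Y)+\sum_{\omega\in Y}r(E_\omega).
\end{equation}

The \emph{core} $\Delta$ of $X_H$ is the union of the paths along which the normal forms of the elements of $H$ are read from the base point $H$. Reducing a word does not enlarge its path. So $\Delta$ lies in any subgraph in which generators of $H$ can be read from the base point, and $\Delta$ is finite when $r(H)$ is finite. The path of a normal form can backtrack only at a vertex with nontrivial group.

Call a vertex of $\Delta$ \emph{special} if it is the base vertex, or has nontrivial group, or has valence at least three in $\Delta$. All other vertices have valence two. Suppose $r(H)\le4$. By \eqref{Erank}, $b_1(\Delta)\le4$ and at most four vertices have nontrivial group. So at most five vertices have valence less than two, and at most eleven have valence at least three. Thus there are at most $16$ special vertices.

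\begin{claim}\label{Corbit}
If $r(H)\le4$, then $G_0$ has no finite orbit on $H\backslash G$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{Corbit}]
Suppose $\mathcal O$ is a finite orbit. Let $Y$ consist of the $s$-edges starting in $\mathcal O$ and the $v$-edges ending in $\mathcal O$. It is connected and has $2|\mathcal O|$ edges. Its vertices are those that meet $\mathcal O$ or $\mathcal Ov^{-1}$.

The set $\mathcal O$ is invariant under $A$, and $\mathcal Ov^{-1}$ is invariant under $D$. So a vertex of $Y$ with trivial group contains at least $8$ points of $\mathcal O$ or at least $20$ points of $\mathcal Ov^{-1}$. There are therefore fewer than $|\mathcal O|/4$ such vertices. By \eqref{Erank},
\[
r(H)>1+2|\mathcal O|-|\mathcal O|/4 ,
\]
which exceeds $4$ if $|\mathcal O|\ge2$.

Hence $\mathcal O$ is a single point $p$. Then $A$ fixes $p$ and $D$ fixes $pv^{-1}$. If these points lie in different vertices, then $b_1(Y)=1$ and both vertex groups are noncyclic. If they lie in the same vertex, then $b_1(Y)=2$. In that case the vertex group contains $A$ and a conjugate of $D$, so it maps onto $\Z_2^3$. In both cases \eqref{Erank} gives $r(H)\ge5$, a contradiction.
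\end{proof}

\begin{claim}\label{Ccount}
There is an absolute constant $K$ with the following property. If $r(H)\le4$, then from any given point at most $5^K(5^K-1)^{d/K}$ sequences of $d$ blocks can be read within $\Delta$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{Ccount}]
Call a point $p$ \emph{full} if all five blocks can be read from $p$ within $\Delta$. Then $\Delta$ contains the $s$-edges starting at $pa$, $pb$ and $pab$. These three points are distinct unless the vertex containing $p$ has nontrivial group. So that vertex is special, and there are at most $16|E|$ full points. Let $K=16|E|+1$.

Suppose all sequences of $K$ blocks can be read within $\Delta$ from some point $p$. Let $\mathcal O_i$ be the set of points reached from $p$ by at most $i$ blocks. For $i<K$ these sets consist of full points, so $\mathcal O_i=\mathcal O_{i+1}$ for some $i$. Each block maps the finite set $\mathcal O_i$ injectively to itself, and hence permutes it. So $\mathcal O_i$ is invariant under $G_0$, contrary to Claim~\ref{Corbit}.

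Thus from each point at most $5^K-1$ sequences of $K$ blocks can be read within $\Delta$. The claim follows by reading $K$ blocks at a time.
\end{proof}

Now let $d$ be large, and suppose $r(\Gamma)\le4$. Among the subgroups $H$ of $G$ that have rank at most four and map onto $\Gamma$, choose one whose core $\Delta$ has the fewest edges.

Since $r(G)\ge5$, some $e\in E\cup\{s,v\}$ is not in $H$. Choose $h\in H$ with the same image in $\Gamma$ as $e$. Then $he^{-1}$ is a nontrivial element of $\langle\!\langle R\rangle\!\rangle$, and its normal form differs from that of $h$ only at the last syllable. By Claim~\ref{Cpiece}, there is a cyclic permutation $ww'$ of $R$ with the following properties. Both $w$ and $w'$ are nonempty products of blocks, $w'$ has $O(d)$ blocks, and $w$ is read along a path $\rho$ in $\Delta$ starting from some point $p$.

\begin{claim}\label{Cedges}
The path $\rho$ uses only $O(d)$ distinct edges.
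\end{claim}

\begin{proof}[Proof of Claim~\ref{Cedges}]
Cut $\Delta$ at its special vertices and at the two end vertices of $\rho$. This gives at most $21$ arcs. The path $\rho$ cannot backtrack inside an arc, so it is a concatenation of whole arcs. It suffices to show that each arc $\beta$ used by $\rho$ has $O(d)$ edges.

The interior vertices of $\beta$ have trivial groups. So $\beta$ determines the word that is read along it, from its first edge to its last. If $\rho$ runs along $\beta$ more than once, this word occurs at two different positions in the cyclic words $R^{\pm1}$. As in Claim~\ref{Cpiece}, $\beta$ then has $O(d)$ edges.

Suppose $\rho=\rho_1\beta\rho_2$ runs along $\beta$ exactly once, and that $\beta$ has more edges than $w'$ has letters $s^{\pm1},v^{\pm1}$. Delete the interior of $\beta$. Attach a new arc along which $w'$ is read from the point $pw$ to the point $p$, with trivial groups at its interior vertices. Call the resulting labelled graph $\Delta'$. It is connected, since the ends of $\beta$ are joined by the detour consisting of $\rho_1$, the new arc and $\rho_2$, each taken backwards. It has the same first Betti number and the same nontrivial vertex groups as $\Delta$, and it has fewer edges.

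Let $H'$ be the group of words read along closed paths at the base point of $\Delta'$. By \eqref{Erank} applied to $\Delta$, we have $r(H')\le4$. Since $ww'=1$ in $\Gamma$, replacing $\beta$ by the detour does not change the image in $\Gamma$ of the word read along a path. So $H'$ maps onto $\Gamma$. Finally, $\Delta'$ maps to $X_{H'}$, by sending the end of a path from the base point with word $w''$ to the coset $H'w''$. The image contains the core of $X_{H'}$. That core therefore has fewer edges than $\Delta$, contrary to the choice of $H$.

So in this case too $\beta$ has $O(d)$ edges.
\end{proof}

Each run of $d$ consecutive blocks in $w$ is read within $\Delta$, starting from $p$ or from the terminal point of an $s$-edge of $\rho$. By Claim~\ref{Cedges}, there are $O(d)$ such starting points. On the other hand, $w$ contains all but $O(d)$ of the $5^d$ sequences of $d$ blocks. By Claim~\ref{Ccount},
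\[
5^d-O(d)\ \le\ O(d)\cdot5^K(5^K-1)^{d/K}.
\]
This is false for large $d$, because $(5^K-1)^{1/K}<5$. Hence $r(\Gamma)\ge5$, and Lemma~\ref{Lrank} follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain}]
Choose $u$ as in Lemma~\ref{Lrank}, and let $Z$, $f$ and $\psi$ be given by Lemma~\ref{LZ}. Then (1) and (2) hold. By Grushko's theorem, $r(\pi_1(Z))=k\,r(\Pi_u)\ge5k$, which is (3).
\end{proof}

\section{Some open questions}\label{Sopen}

A closed orientable 3-manifold of Heegaard genus $g$ has Morse number $2g+2$. So in the remaining dimension Arnold's question takes the following form.

\begin{question}
Is $i(Q)=2g+2$ for every closed orientable 3-manifold $Q$ of Heegaard genus $g$?
\end{question}

The manifolds of \cite{Li} are natural test cases. Our method does not apply to them. Lemma~\ref{Lshear} uses two dimensions for $F$, one for the circle, and at least one for the shear.

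In Theorem~\ref{Tclosed} the difference between the two numbers is unbounded, but our upper bound for their ratio only tends to $3/4$.

\begin{question}
Can $i(Q)/\Morse(Q)$ be arbitrarily small for closed 4-manifolds?
\end{question}

The shear need not take the graph of a symplectomorphism to another such graph. So our argument does not answer the corresponding question about fixed points.

\begin{question}
Can a nondegenerate Hamiltonian diffeomorphism of a closed symplectic 4-manifold have fewer fixed points than the Morse number of the manifold?
\end{question}

\begin{thebibliography}{99}

\bibitem{A} V. I. Arnold, \emph{First steps in symplectic topology}, Russian Math. Surveys \textbf{41} (1986), no.~6, 1--21.

\bibitem{AO} G. N. Arzhantseva and A. Yu. Ol'shanskii, \emph{The class of groups all of whose subgroups with lesser number of generators are free is generic}, Math. Notes \textbf{59} (1996), 350--355.

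\bibitem{B} J.-F. Barraud, \emph{A Floer fundamental group}, arXiv:1404.3266.

\bibitem{D} M. Damian, \emph{On the stable Morse number of a closed manifold}, Bull. London Math. Soc. \textbf{34} (2002), 420--430.

\bibitem{DG} G. Dimitroglou Rizell and R. Golovko, \emph{The stable Morse number as a lower bound for the number of Reeb chords}, arXiv:1510.08838.

\bibitem{G} W. Gong, \emph{Two degenerate intersections of Clifford tori in $S^2\times S^2$ and $\mathbb{C}P^2$}, arXiv:2610.02965.

\bibitem{H} H. Hofer, \emph{Lagrangian embeddings and critical point theory}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{2} (1985), 407--462.

\bibitem{J} H. Jiao, \emph{A smooth Hamiltonian diffeomorphism with two fixed points on $S^2\times S^2$}, arXiv:2609.33626.

\bibitem{La} F. Laudenbach, \emph{A proof of Morse's theorem about the cancellation of critical points}, C. R. Math. Acad. Sci. Paris \textbf{351} (2013), 483--488; arXiv:1307.2545.

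\bibitem{LSi} F. Laudenbach and J.-C. Sikorav, \emph{Persistance d'intersection avec la section nulle au cours d'une isotopie hamiltonienne dans un fibr\'e cotangent}, Invent. Math. \textbf{82} (1985), 349--357.

\bibitem{Li} T. Li, \emph{Rank and genus of 3-manifolds}, J. Amer. Math. Soc. \textbf{26} (2013), 777--829; arXiv:1106.6302.

\bibitem{LS} R. C. Lyndon and P. E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{M} J. Milnor, \emph{Lectures on the $h$-cobordism theorem}, Princeton University Press, 1965.

\bibitem{OP} K. Ono and A. Pajitnov, \emph{On the fixed points of a Hamiltonian diffeomorphism in presence of fundamental group}, arXiv:1405.2505.

\bibitem{O1} OpenAI, \emph{A nondegenerate counterexample to the Morse-number Arnold bound}, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, \emph{Hamiltonian fixed points below the stable Morse number}, preprint, 2026, github.com/openai/math.

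\bibitem{Se} J.-P. Serre, \emph{Trees}, Springer, 1980.

\end{thebibliography}

\end{document}
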